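\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\e}{\varepsilon}
\newcommand{\calr}{\mathcal R}
\newcommand{\g}{\mathcal G}
\newcommand{\h}{\mathcal H}
\newcommand{\ax}{\mathcal A}
\newcommand{\n}{\mathfrak n}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\DeclareMathOperator{\VolB}{VolB}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{\Large $\mathrm{Ric}_2$ PINCHED MANIFOLDS OF DIMENSION AT LEAST FIVE\\ ARE FLAT OR COMPACT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
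\parskip 8pt
\parindent 0pt
\maketitle

\begin{abstract}
\noindent Deruelle, Lee, Schulze, Simon and Topping proved that a complete PIC1 pinched manifold is flat or compact. We show that in dimensions $n\geq5$ it is enough to pinch the second intermediate Ricci curvature, with an arbitrary positive constant. No sign is imposed on the isotropic or sectional curvatures, and no curvature bound or volume growth is assumed. The proof combines a decay estimate for the average scalar curvature, which comes from the Bianchi identity, with an analysis of collapsed limit spaces. Ricci flow serves only as a local mollifier.
\end{abstract}

\section{Introduction}

A pinching condition compares the curvatures at a point with each other and says nothing about their size. Even so, several such conditions force a complete non-flat manifold to be compact, as a positive lower Ricci bound would. This paper asks how little of the curvature tensor has to be pinched for that to happen.

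\subsection{Pinching theorems}

The model result was conjectured by Hamilton. Its proof, which follows earlier work of Chen--Zhu \cite{CZ}, is due to Lott, Deruelle--Schulze--Simon and Lee--Topping.

\begin{thm}[\cite{Lott,DSS1,LT1}]\label{3D}
A complete three-manifold with $\Ric\geq\e\,\Scal\geq0$ for some $\e>0$ is flat or compact.
\end{thm}

Ricci pinching does not suffice in higher dimensions. For every $n\geq4$, Yin \cite[Theorem A]{Yin} has constructed complete non-compact manifolds with $\Ric\geq\e\,\Scal>0$. Such examples are excluded if $\e$ is large enough \cite[Theorem B]{Yin}, or if the metric is K\"ahler \cite{DJ}. For Riemannian metrics and arbitrary $\e$, the closest result to ours is the following, which removed additional hypotheses from \cite{LT2,DSS2}. Here $\calr$ is the curvature tensor and $\mathcal I$ is that of the unit sphere.

\begin{thm}[{Deruelle--Lee--Schulze--Simon--Topping \cite[Theorem 1.3]{DLSST}}]\label{PIC1}
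Suppose $(M^n,g)$ is complete, $n\geq3$, and $\calr-\e\,\Scal\cdot\mathcal I\in\mathrm{C_{PIC1}}$ for some $\e\in(0,\frac1{n(n-1)})$. Then $(M,g)$ is flat or compact.
\end{thm}

There is a second, weaker, condition that reduces to Ricci pinching when $n=3$. We write $K$ for sectional curvature.

\begin{defn}
Given $\e>0$, a Riemannian manifold is \emph{$\Ric_2$ pinched with constant $\e$}, or \emph{$\e$-pinched} for short, if for all orthonormal tangent vectors $u,v,w$,
\begin{equation}\label{pinch}
K(u,v)+K(u,w)\geq\e\,\Scal\geq0.
\end{equation}
\end{defn}

\begin{thm}[Main theorem]\label{main}
Suppose $n\geq5$ and $(M^n,g)$ is a complete Riemannian manifold that is $\Ric_2$ pinched with some constant $\e>0$. Then $(M,g)$ is flat or compact.
\end{thm}

Testing the hypothesis of Theorem \ref{PIC1} on the bivectors $u\wedge(v+iw)$ gives \eqref{pinch}, so Theorem \ref{main} contains Theorem \ref{PIC1} for $n\geq5$. All the other PIC1 inequalities have been discarded. For instance, the curvature tensor of $\mathbb{CP}^m$, $m\geq 2$, is $\Ric_2$ pinched but not PIC1 pinched. Condition \eqref{pinch} allows negative sectional and isotropic curvatures. It also holds whenever $0\leq\delta K_{\max}\leq K_{\min}$ pointwise, however small $\delta>0$ may be.

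\begin{rmk}
We do not settle the case $n=4$, where the proof of the basic Lemma \ref{bianchi} breaks down. Nor do we decide whether the theorem persists when \eqref{pinch} is replaced by the analogous bound for sums of $k$ sectional curvatures, $3\leq k\leq n-2$. For $k=n-1$ it fails, by Yin's examples.
\end{rmk}

\subsection{Outline of the proof of Theorem \ref{main}}

The proof of Theorem \ref{PIC1} blows down an immortal Ricci flow that remains PIC1 pinched. We have no such flow here, and work mainly with the original metric. Suppose it is neither flat nor compact, and set
$$\Theta(x,r):=\frac{r^2}{\VolB(x,r)}\int_{B(x,r)}\Scal .$$

We first show that once $\Theta(x,r)$ is small, it decays at a definite rate as $r$ decreases (Theorem \ref{decay}). The reason is that the Einstein tensor is divergence-free and uniformly positive relative to $\Scal$, so it obeys a monotonicity formula like that of a stationary varifold. The decay lets us mollify the metric, by running Ricci flow for a time that depends on the point. The result is a pinched metric with bounded geometry on the scale $s=\Scal^{-1/2}$, although it may be collapsed (Theorem \ref{smooth}).

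We then blow down this metric. Away from the set $\{s=0\}$, which is not empty, the limit is locally a quotient of a pinched manifold by a nilpotent group. Volume comparison in the quotient shows that its dimension is at most two, and the Bianchi identity excludes dimension one. In dimension two, a stability argument produces a Killing field that vanishes along an axis running into a singular point. Volume comparison weighted by the length of this field gives the final contradiction.

Several ingredients are borrowed. We handle collapse by lifting a Ricci flow with the exponential map of a later time, as in \cite{DLSST}. Our local flows are built by the method of Hochard \cite{Hochard} and Simon--Topping \cite{ST}. Hessian comparison under intermediate Ricci bounds is classical \cite{Shen}, and testing a non-divergence operator on distance functions goes back at least to Cabr\'e \cite{Cabre}. The contracted Bianchi identity also plays a leading role in \cite{Yin}. The conformal metric in Lemma \ref{noaxis} is that of Hsiang--Lawson \cite{HL}, and the second variation argument there is modelled on Schoen--Yau \cite{SY}.

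Sections \ref{cond}--\ref{lift} collect the comparison and smoothing lemmas. The decay estimate is proved in Section \ref{decay_sect}, limit spaces are studied in Section \ref{limits}, and the proof is completed in Section \ref{final}.

\section{The $\Ric_2$ curvature condition}\label{cond}

Throughout, manifolds are connected and $n\geq5$. Until Section \ref{limits}, positive constants $c,C$ depend only on $n$ and $\e$ unless otherwise indicated. We write $\g$ for the Euclidean metric and $\B_r$ for the ball of radius $r$ about $0\in\R^n$.

The algebraic curvature tensors satisfying \eqref{pinch} form a closed convex cone $\mathrm C_\e$. By averaging, $\sum_{i=1}^lK(u,v_i)\geq\frac l2\e\,\Scal$ for orthonormal $u,v_1,\dots,v_l$ with $l\geq2$. Hence $\Ric\geq\e\,\Scal$ and $K(u,v)\leq\Ric(u,u)$, and so $|K|\leq\Scal$. Moreover, the sum of the sectional curvatures of the coordinate planes in any subspace of dimension at least three is at least $\e\,\Scal$. For the subspace $u^\perp$ this sum is $G(u,u)$, where $G:=\frac12\Scal\,g-\Ric$. Together with the contracted Bianchi identity this gives
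\begin{equation}\label{G}
\e\,\Scal\leq G\leq(\tfrac12-\e)\Scal,\qquad\tr G=\tfrac{n-2}2\Scal,\qquad\dv G=0.
\end{equation}

Let $d$ be the distance from a closed set, and let $\gamma:[0,\ell]\to M$ be a minimising geodesic from that set to $z$. By the second variation formula, at $z$ the Hessian $\nabla^2d$ annihilates $\gamma'$, and
\begin{equation}\label{hess}
\nabla^2d(e_1,e_1)+\nabla^2d(e_2,e_2)\leq\frac2\ell-\e\int_0^\ell\frac{t^2}{\ell^2}\Scal(\gamma(t))\,dt
\end{equation}
for orthonormal $e_1,e_2\perp\gamma'$. This is meant in the barrier sense: it holds for the upper barriers $t+d(\gamma(t),\cdot)$, with an error that vanishes as $t\downarrow0$.

\begin{rmk}\label{algebra}
Suppose $P$ and $T$ are symmetric matrices, any two eigenvalues of $P$ have non-negative sum, and $0\leq T\leq\frac12\tr T$. Then $\langle T,P\rangle\geq0$. Indeed, if $P$ has a negative eigenvalue $-\beta$, with unit eigenvector $e$, then $\langle T,P\rangle\geq\beta(\tr T-2T(e,e))$.
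\end{rmk}

\begin{lem}\label{bianchi}
Suppose $(M,g)$ is $\e$-pinched and $d$ is the distance from a closed set. On any open set where $d$ is positive and realised by geodesics, we have the inequality of measures
$$\dv(G\nabla d)\leq\frac{\tr G-G(\nabla d,\nabla d)}{d},\qquad\text{and hence}\qquad\dv\big(G\nabla\tfrac{d^2}2\big)\leq\tr G.$$
\end{lem}

\begin{proof}
We have $\dv(G\nabla d)=\langle G,\nabla^2d\rangle$. As $d$ is locally semiconcave and $G\geq0$, the singular part of this measure is non-positive. At a point of twice differentiability, let $T$ and $P$ be the restrictions of $G$ and $\frac1dg-\nabla^2d$ to $\nabla d^\perp$. For a unit vector $e\perp\nabla d$,
$$\tr T-2T(e,e)=\tfrac{n-5}2\Scal+\Ric(\nabla d,\nabla d)+2\Ric(e,e)\geq0.$$
So $\langle T,P\rangle\geq0$ by \eqref{hess} and Remark \ref{algebra}.
\end{proof}

\begin{lem}\label{doubling}
Suppose $(M,g)$ is complete, non-compact and $\e$-pinched. Put $\mu_g:=\Scal\,d\mathrm{vol}$ and $D:=\frac n{2\e}$. Then for $x\in M$ and $0<r\leq R$,
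$$(r/R)^D\mu_g(B(x,R))\leq\mu_g(B(x,r))\leq C\,(r/R)\,\mu_g(B(x,R)).$$
\end{lem}

\begin{proof}
Let $f(t)=\mu_g(B(p,t))$. Testing Lemma \ref{bianchi} against decreasing functions of $d(p,\cdot)$ and using \eqref{G} gives $\e tf'\leq\frac n2f$. This is the first inequality. For the second, assume $r\leq R/2$ and take $p$ at distance $R$ from $x$. The first inequality gives
$$\mu_g(B(x,r))\leq f(R+r)-f(R-r)\leq C\tfrac rRf(2R)\leq C\tfrac rR\mu_g(B(x,R)).\qedhere$$
\end{proof}

Thus both $\mu_g$ and the volume are doubling measures. In particular, $\Theta(x,r)>0$ for all $x$ and $r$ unless $g$ is flat.

\section{An integral Toponogov lemma}

\begin{lem}\label{topo}
Suppose $(M,g)$ is complete, non-compact and $\e$-pinched, and $\Theta(x,1)\leq\eta\leq1$. If $y_1,y_2,z\in\overline{B(x,1)}$ and $p$ is a midpoint of $y_1$ and $y_2$, then
$$d(z,p)^2\geq\tfrac12d(z,y_1)^2+\tfrac12d(z,y_2)^2-\tfrac14d(y_1,y_2)^2-C\eta^{1/(6n+2)}.$$
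\end{lem}

\begin{proof}
Let $f_z(q)$ be the least integral of $\Scal$ along a minimising geodesic from $z$ to $q$. Since $K\geq-\Scal$, second variation gives $\nabla^2\frac12d(z,\cdot)^2\leq(1+Cf_z)g$ on $B(x,6)$, in the barrier sense, for $z\in B(x,3)$. Set
$$\langle y,z\rangle_q:=\tfrac12\big(d(q,y)^2+d(q,z)^2-d(y,z)^2\big).$$
Integrating the Hessian bound along the geodesic $[qy]$ gives, for almost all $q,y,z\in B(x,3)$,
\begin{equation}\label{hinge}
\langle y,z\rangle_q\geq\langle\exp_q^{-1}y,\exp_q^{-1}z\rangle-C\int_{[qy]}f_z.
\end{equation}
The segment inequality \cite[Theorem 2.11]{CC1} bounds the average of $\int_{[qy]}f$ over $q,y\in B(x,r)$ by $Cr$ times the average of $f\geq0$ over $B(x,2r)$. Applying it twice, the error in \eqref{hinge} has average at most $C\eta$.

Let $\sigma=\eta^{1/(3n+1)}$ and $y_3=z$. By Bishop--Gromov we can move each of $p,y_1,y_2,y_3$ by at most $\sigma$ so that the errors in \eqref{hinge} for the triples $(p,y_a,y_b)$, $a\neq b$, are at most $C\sigma$. Hence the original points satisfy an approximate form of the inequality of Lang--Schroeder \cite{LS}:
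$$\sum_{a,b}\lambda_a\lambda_b\langle y_a,y_b\rangle_p\geq-C\sigma\qquad\text{for }\lambda\in[0,1]^3.$$
Take $\lambda=(1,1,\sqrt\sigma)$. The terms with $a,b\leq2$ cancel, leaving $\langle y_1,z\rangle_p+\langle y_2,z\rangle_p\geq-C\sqrt\sigma$. This is the claim.
\end{proof}

By a \emph{$(j,\delta)$-strainer of size $r$} at $x$ we mean points $a_{\pm1},\dots,a_{\pm j}$ at distance $r$ from $x$ with $d(a_k,a_{-k})^2\geq(4-\delta)r^2$, and $d(a_k,a_l)^2\geq(2-\delta)r^2$ for $l\neq\pm k$. For $j=0$ there is no condition.

\begin{rmk}\label{persist}
Suppose $\Theta(x,r)\leq1$. Replacing each $a_k$ by a midpoint of $x$ and $a_k$, and applying Lemma \ref{topo} twice to each pair, turns a $(j,\delta)$-strainer of size $r$ into a $(j,\delta+C\Theta(x,r)^{1/(6n+2)})$-strainer of size $r/2$.
\end{rmk}

\section{Lifting and local flow lemmas}\label{lift}

The first lemma lets us compare averages on a manifold with averages on a local cover.

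\begin{lem}\label{count}
Suppose $(M,g)$ is complete and $\varphi:\B_{8R}\to M$ is a local diffeomorphism with $\varphi(0)=x$ and $\frac12\g\leq\varphi^*g\leq2\g$. Put $V=\VolB(x,2R)$. Then each point of $M$ has at most $CR^n/V$ preimages in $\B_R$, and each point of $B(x,2R)$ has at least $cR^n/V$ preimages in $\B_{7R}$.
\end{lem}

\begin{proof}
We have $\varphi(\B_R)\subset B(x,2R)$. For $y,z\in B(x,2R)$, lifting a path of length less than $4R$ injects the preimages of $y$ in $\B_R$ into the preimages of $z$ in $\B_{7R}$. Integrate the resulting inequality in $z$ for the first claim, and in $y$ for the second.
\end{proof}

We use the following consequence of Hochard's conformal completion \cite[Corollaire IV.1.2]{Hochard} and Shi's existence theorem \cite{Shi}; see also \cite{LT1}.

\begin{lem}[Hochard]\label{hochard}
Suppose $(N,h)$ is possibly incomplete, with $|\calr|\leq r^{-2}$. Then on $\{x:B(x,r)\Subset N\}$ there is a Ricci flow starting at $h$, defined for $t\in[0,c(n)r^2]$, with $|\calr|\leq C(n)r^{-2}$.
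\end{lem}

\begin{lem}[The local flow lemma]\label{flow}
Suppose $(M,g)$ is complete, non-compact and $\e$-pinched, $\alpha\in(0,1)$, and $\rho:M\to[0,\infty)$ is a $1$-Lipschitz function with $\Theta(x,r)\leq(r/\rho(x))^\alpha$ whenever $0<r\leq\rho(x)$. Define
$$a(x,t):=t^{-1}\Theta(x,\sqrt t),\qquad b(x,t):=a(x,t)+\rho(x)^{-2}\big(t/\rho(x)^2\big)^D.$$
Then there is a Ricci flow on $\{(x,t):0\leq t<c\rho(x)^2\}$, starting at $g$, such that for $t>0$:
\begin{itemize}
\item[(a)] $|\nabla^l\calr|\leq C_l\,t^{-l/2}b$ for all $l\geq0$;
\item[(b)] $|g(t)-g|_g\leq C(t/\rho^2)^{\alpha/2}$;
\item[(c)] wherever $b\leq2a$, we have $\calr\in\mathrm C_{\e/2}$ and $\Scal\geq ca$.
\end{itemize}
The constants may depend also on $\alpha$.
\end{lem}

\begin{proof}
Unmarked balls and distances refer to $g$. During the proof we allow a constant $\eta$ with $0\leq\eta\leq\inf\rho^{-2}$ to be added to $b$. For $t\leq\rho^2$ we have
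\begin{equation}\label{bbound}
b\leq3t^{-1}(t/\rho^2)^{\alpha/2}.
\end{equation}
By doubling, $b(y,t)$ changes by a bounded factor when $t$ does, and
\begin{equation}\label{poly}
b(z,t)\leq C\big(1+d(y,z)/\sqrt t\,\big)^Cb(y,t)\qquad\text{if }d(y,z)\leq\rho(y)/2.
\end{equation}
Consequently a bound $|\calr|\leq Cb$ implies (b), and by Shi's local estimates it implies (a) on a smaller region.

\textbf{Step 1: an a priori estimate.} \emph{There is $A=A(n,\e)$ with the following property. For each $A'$ there is $L$ such that, if a Ricci flow from $g$ on $B(x,\rho(x)/8)\times[0,T]$ has $|\calr|\leq A'b$ and $T\leq\rho(x)^2/L^2$, then at $(x,T)$ we have $|\calr|\leq Ab$ and (c) holds.}

Consider a sequence of such flows with $A'$ fixed and $L\to\infty$, scaled so that $T=1$. By \eqref{bbound}, $|\calr|\leq o(1)t^{\alpha/2-1}$. Pull each flow back by the exponential map of $g(1)$ at $x$. We obtain flows $h(t)$ on balls exhausting $\R^n$. They converge to $\g$ locally uniformly for $t\in[0,1]$, and smoothly for $t>0$.

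Put $\bar b=b(x,1)$. By doubling, Fubini's theorem and Lemma \ref{count}, the lifts of $\Scal_g$ and of $b(\cdot,t)$ have integral at most $CR^C\bar b$ over $\B_R$, for each $R\geq1$ and all $t\leq 1$. Here $C$ is independent of $A'$. After passing to a subsequence, $\calr_{h(t)}/\bar b$ converges smoothly for $t>0$ to a solution $W$ of the Euclidean heat equation. The integrals of $|W(t)|$ over $\B_R$ grow polynomially in $R$, uniformly in $t$. Also $\calr_{h(0)}/\bar b$ converges to a measure $W_0$ with values in $\mathrm C_\e$, and $|W_0|(\B_R)\leq CR^C$.

We check that $W$ attains $W_0$. Fix a compactly supported test tensor $\Phi$. Integrating the evolution of the connection back from time $1$ gives $|\nabla^{h(t)}\Phi|\leq C't^{(\alpha-1)/2}$, where $C'$ may depend on $\Phi$ and $A'$. Hence
$$\Big|\frac d{dt}\int\langle\calr,\Phi\rangle\,d\mathrm{vol}_{h(t)}\Big|\leq\int|\nabla\calr||\nabla\Phi|+C\int|\calr|^2|\Phi|\leq C'\bar b\,t^{\alpha/2-1}.$$
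This is integrable in $t$, so $W(t)\to W_0$ as $t\downarrow0$, and $W(1)$ is the convolution of $W_0$ with the heat kernel.

Its value at the origin therefore lies in $\mathrm C_\e$, and is bounded independently of $A'$. If $\bar b\leq2a(x,1)$, then Lemma \ref{count} gives $|W_0|(\B_8)\geq c$. That value then has scalar curvature at least $c$, so it lies in the interior of $\mathrm C_{\e/2}$. Step 1 follows by contradiction.

\textbf{Step 2: construction.} Assume first that $\rho$ has compact support and $\eta>0$. Set $t_k=4^kt_0$ and $U_k=\{\rho>L\sqrt{t_k}\}$, with $L$ large. We construct the flow on $U_k\times[0,t_k]$, with $|\calr|\leq Ab$, by induction on $k$. For $k=0$ and $t_0$ small, this follows from Lemma \ref{hochard} and continuity. Indeed $\eta>0$, and we may assume $|\calr_g|\leq\frac A2\Scal_g$.

Given the flow up to time $t_k$, \eqref{bbound} shows that $|\calr|\leq3AL^{-\alpha}/t_k$ on $U_k$ at that time. Lemma \ref{hochard} extends the flow to time $t_{k+1}$, with $|\calr|\leq C/t_k$, outside a $C\sqrt{t_k}$-neighbourhood of $\partial U_k$. For $x\in U_{k+1}$ this region contains $B(x,\rho(x)/4)$.

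Let $y\in B(x,\rho(x)/8)$. On $[t_k,t_{k+1}]$ the function $|\calr|$ is a subsolution of $\partial_tu=\Delta u+Ct_k^{-1}u$. By Laplacian comparison and the distance distortion bound $\partial_td_{g(t)}\geq-Ct_k^{-1/2}$, the function
$$C_1A\,b(y,t_k)\,e^{C_1(t-t_k)/t_k}\cosh\big(d_{g(t)}(y,\cdot)/\sqrt{t_k}\big)$$
is a supersolution for large $C_1$. It dominates $|\calr|$ at time $t_k$, by \eqref{poly}. It also dominates on the boundary of $B_{g(t)}(y,c\rho(y))$ when $L$ is large, because $t_kb(y,t_k)\geq(t_k/\rho(y)^2)^{D+1}$. Thus $|\calr|\leq A'b$ at $y$, with $A'$ independent of $L$. For $L$ large, Step 1 improves $A'$ to $A$ at $x$. This completes the induction.

In general, apply this to $\min(\rho,(j-d(p,\cdot))_+)$ with $\eta=j^{-2}$, and let $j\to\infty$. The curvatures are locally uniformly bounded up to $t=0$. By the local derivative estimates for smooth initial data, a subsequence converges smoothly. The limit has $|\calr|\leq Ab$ with $\eta=0$, and Step 1 gives (c).
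\end{proof}

\section{Decay of the average curvature}\label{decay_sect}

\begin{thm}\label{decay}
There exist $\delta,\alpha\in(0,1)$ and $C$, depending only on $n$ and $\e$, such that the following holds. Suppose $(M,g)$ is complete, non-compact and $\e$-pinched, and $\Theta(x,R)\leq\delta$. Then
$$\Theta(x,r)\leq C(r/R)^\alpha\,\Theta(x,R)\qquad\text{for all }r\leq R.$$
\end{thm}

We begin by passing the Bianchi identity to a Euclidean limit.

\begin{lem}\label{euclid}
Suppose $N_i$ are $\e$-pinched $n$-manifolds, and either
\begin{itemize}
\item[(i)] they are complete and converge in the pointed Gromov--Hausdorff sense to $U=\R^j$, or
\item[(ii)] $N_i=(U,h_i)$, where $U\subset\R^n$ is a ball and $h_i\to\g$ uniformly.
\end{itemize}
Suppose $c_i>0$ and $c_i\Scal\,d\mathrm{vol}$ converges to a Radon measure $\mu$ on $U$. Let $f_i$ be locally uniformly Lipschitz functions converging to $f$, such that the measures $c_i\dv(G\nabla f_i)$ have locally bounded mass and converge to $\lambda$. If $0\leq\nabla^2f\leq\g$ and $\Delta f\geq N$, then $\lambda\geq\frac{N-2}2\mu$.
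\end{lem}

\begin{proof}
Call a convergent, locally uniformly Lipschitz sequence $\phi_i$ \emph{tame} if $c_i\dv(G\nabla\phi_i)$ has locally bounded mass. Squared distances from convergent points are tame. Indeed, Lemma \ref{bianchi} bounds the measures from above, and integration by parts bounds their integrals against cut-offs. Smooth functions of finitely many tame sequences are tame. If $\phi_i$ is tame and tends to zero, then integration by parts and \eqref{G} give
\begin{equation}\label{strong}
c_i\int\Scal\,|\nabla\phi_i|^2\to0\quad\text{locally.}
\end{equation}

Differences of squared distances provide, locally, tame sequences $u_i^a$ converging to the coordinates $x^a$. Apply \eqref{strong} to $d(p_i,\cdot)-|u_i-p|$ away from $p=\lim p_i$. It shows that $|\sum_ae_a\nabla u^a_i|\to1$ in $L^2(c_i\Scal\,d\mathrm{vol})$, where $e=(x-p)/|x-p|$. Using finitely many $p$, we find that $\langle\nabla u_i^a,\nabla u_i^b\rangle\to\delta^{ab}$ in the same sense. Along a subsequence, therefore,
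$$c_iG(\nabla u_i^a,\nabla u_i^b)\to G^{ab}=\tfrac12\delta^{ab}\mu-Q^{ab},\qquad c_i\dv(G\nabla u_i^a)\to\beta^a,$$
where $Q\geq0$ and $\tr Q\leq\mu$, with $\tr Q=\mu$ in case (ii).

If $\phi_i$ is tame with smooth limit $\phi$, then \eqref{strong} applied to $\phi_i-\phi(u_i)$ gives
$$c_i\dv(G\nabla\phi_i)\to G^{ab}\partial_a\partial_b\phi+\beta^a\partial_a\phi.$$
Lemma \ref{bianchi} now yields $\sum_aG^{aa}+\langle\beta,x-p\rangle\leq\frac{n-2}2\mu$. In case (i) we let $p\to\infty$ in each direction to get $\beta=0$. In case (ii) the inequality reads $\langle\beta,x-p\rangle\leq0$ for all nearby $p$, and again $\beta=0$.

Finally, let $f^\sigma$ be a mollification of $f$, and let $\phi\geq0$ be a test function. Integrating by parts twice, onto the tame sequence $\phi(u_i)$, shows that $\int\phi\,d\lambda$ differs from $\int\phi\,\partial_a\partial_bf^\sigma\,dG^{ab}$ by $O(\sup|f-f^\sigma|)$. The latter integral is at least $(\frac N2-1)\int\phi\,d\mu$.
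\end{proof}

We prove Theorem \ref{decay} by downward induction on $j\in\{0,\dots,n\}$. Let $(H_j)$ be the statement of the theorem under the extra hypothesis that $x$ has a $(j,\delta)$-strainer of size $R$.

Consider complete, non-compact, non-flat, $\e$-pinched manifolds $(M_i,g_i,x_i)$ with $\Theta(x_i,1)\to0$. Put $V_i=\VolB(x_i,1)$ and $c_i=\mu_{g_i}(B(x_i,1))^{-1}$. Along a subsequence they converge to a pointed space $(X,x)$, while $V_i^{-1}d\mathrm{vol}$ and $c_i\mu_{g_i}$ converge to doubling measures $\nu$ and $\mu$. We call this a \emph{flat limit}, and write
$$\bar\Theta(r):=r^2\mu(B(x,r))/\nu(B(x,r)).$$
By Lemmas \ref{doubling} and \ref{topo}, $X$ is a non-compact Alexandrov space of non-negative curvature and dimension at most $n$.

\begin{lem}\label{cone}
Suppose $j=n$, or that $(H_{j+1})$ holds. If a flat limit is a metric cone $\R^j\times Y$ with vertex $x$, then $\bar\Theta(t)\to0$ as $t\downarrow0$.
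\end{lem}

\begin{proof}
Let $r=d(x,\cdot)$. If $R_i\to\infty$ slowly, the functions $r_i=R_i-d(\cdot,M_i\setminus B(x_i,R_i))$ converge to $r$. By Lemma \ref{bianchi}, $\dv(G\nabla r_i)\geq-o(1)\Scal$ on bounded sets. Let $\lambda$ and $\kappa$ be subsequential limits of $c_i\dv(G\nabla\frac{r_i^2}2)$ and $c_iG(\nabla r_i,\nabla r_i)$. Then, for compactly supported $\psi$,
\begin{equation}\label{mono}
\lambda\geq\kappa,\qquad\e\mu\leq\kappa\leq(\tfrac12-\e)\mu,\qquad\int\psi(r)\,d\lambda=-\int r\psi'(r)\,d\kappa.
\end{equation}
We will find $N\in[1,n]$ such that
\begin{equation}\label{goal}
\lambda\geq\tfrac{N-2}2\mu,\qquad\text{and}\qquad\liminf_{t\downarrow0}t^{-N'}\nu(B(x,t))>0\quad\text{for every }N'>N.
\end{equation}
This suffices. It gives $\lambda\geq q\kappa$ with $q=\max(1,\frac{N-2}{1-2\e})>N-2$. By \eqref{mono}, $t^{-q}\int\psi(r/t)\,d\kappa$ is then increasing in $t$ for $\psi\geq0$. So $\mu(B(x,t))=O(t^q)$, and $\bar\Theta(t)\to0$.

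If $Y$ is a point, then $\nu$ is a multiple of Lebesgue measure \cite[I, Proposition 1.35]{CC2}, and Lemma \ref{euclid}(i) gives \eqref{goal} with $N=j$. Otherwise let $E=\R^j\times\{\text{vertex}\}$. This set is porous and $\mu$ is doubling, so $\mu(E)=0$. As $\lambda\geq0$, it is enough to work on $X\setminus E$.

\textbf{Step 1: Euclidean charts.} A point $y\notin E$ has a $(j+1,0)$-strainer. Choose $y_i\to y$. For some $r_0>0$ and all large $i$, $(H_{j+1})$ gives $\Theta(z,t)\leq o(1)t^\alpha$ for all $z\in B(y_i,r_0)$ and $t\leq r_0$. Apply Lemma \ref{flow} with $\rho=(r_0-d(y_i,\cdot))_+$. If $t_i\to0$ slowly, then on $B(y_i,r_0/2)$ both the curvature of $g_i(t_i)$ and $|g_i(t_i)-g_i|$ tend to zero. Its exponential map at $y_i$ is thus a local diffeomorphism $\varphi_i$ from a fixed ball $U\subset\R^n$, with $\varphi_i^*g_i\to\g$ uniformly. A subsequence of the $\varphi_i$ converges to a $1$-Lipschitz map $\pi:U\to X$.

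Shrink $U$ so that Lemma \ref{count} applies. For Lipschitz $\psi$ of compact support in $U$, the functions $z\mapsto V_i\sum_{\varphi_i^{-1}(z)}\psi$ are uniformly bounded and uniformly Lipschitz. We may assume they converge, to $\bar\psi$ say. If measures $\omega_i$ on $M_i$ have locally bounded mass and converge to $\omega$, then $V_i\varphi_i^*\omega_i$ converges to the measure $\hat\omega$ given by $\int\psi\,d\hat\omega=\int\bar\psi\,d\omega$. In particular $\hat\nu$ is Lebesgue measure, and $\widehat{f\omega}=(f\circ\pi)\hat\omega$. By Lemma \ref{count}, $\bar\psi(y)>0$ for some $\psi\geq0$. Hence $\hat\omega\geq0$ implies $\omega\geq0$ near $y$.

\textbf{Step 2: the function $\hat r=r\circ\pi$.} Lift the geodesics running to $x_i$ and to $\partial B(x_i,R_i)$. In the limit, every point of $U$ lies inside a straight segment, of locally uniform length on both sides, along which the $1$-Lipschitz function $\hat r$ has slope one. So $\hat r$ is $C^{1,1}$, and these segments project to rays from $x$.

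Along almost every segment, $P=\nabla^2\hat r$ satisfies $P'=-P^2$. The corresponding ray meets $E$ only at $x$, and the transition maps between charts converge to Euclidean isometries. Hence this solution continues for all $r\in(0,\infty)$, which forces $0\leq P\leq1/r$. It follows that $0\leq\nabla^2\frac{\hat r^2}2\leq\g$, and that $\Delta\frac{\hat r^2}2=1+r\tr P$ is increasing along the segments.

\textbf{Step 3: the choice of $N$.} The measures $V_i^{-1}\Delta\frac12d(x_i,\cdot)^2$ converge to the Laplacian of $r^2/2$ on the limit space $(X,\nu)$. Their lifts converge to $\Delta\frac{\hat r^2}2$. By Steps 1 and 2, this Laplacian equals $H\nu$ off $E$, where $1\leq H\leq n$ and $H\circ\pi=\Delta\frac{\hat r^2}2$. In particular $H$ increases along almost every ray.

Let $N$ be the essential infimum of $H$. Lemma \ref{euclid}(ii) gives $\hat\lambda\geq\frac{N-2}2\hat\mu$ in each chart, which proves the first part of \eqref{goal}. For the second part, we have $\int\psi H\,d\nu=-\int r\,\partial_r\psi\,d\nu$ for Lipschitz $\psi$ compactly supported off $E$. So $\nu$ disintegrates along rays, with densities $\theta$ satisfying $(r\theta)'=H\theta$. Given $N'>N$, a set of rays of positive measure has $H\leq N'$ for all small $r$. On each of these, $\theta$ is bounded below near $x$ by a positive multiple of $r^{N'-1}$.
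\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
Suppose $j=n$, or that $(H_{j+1})$ holds. We claim that there are $\delta'>0$ and $k_0$ such that, if $\Theta(x,R)\leq\delta'$ and $x$ has a $(j,\delta')$-strainer of size $R$, then
\begin{equation}\label{half}
\Theta(x,2^{-k}R)\leq\tfrac12\Theta(x,R)\quad\text{for some }k\in\{1,\dots,k_0\}.
\end{equation}
Otherwise we obtain a flat limit with a $(j,0)$-strainer at $x$ and $\inf_{(0,1]}\bar\Theta>0$. Its tangent cone at $x$ is a metric cone $\R^j\times Y$; see \cite{BGP}. Choose $t_l\leq1/l$ with $\bar\Theta(t_l)\leq2\inf_{(0,1/l]}\bar\Theta$, and rescale by $1/t_l$. A diagonal argument exhibits this cone as a flat limit with $\inf_{(0,1]}\bar\Theta>0$. This contradicts Lemma \ref{cone}.

Now start with $\delta\ll\delta'$ and iterate \eqref{half}. As long as the iteration continues, doubling gives $\Theta(x,2^{-k}R)\leq C2^{-k/k_0}\Theta(x,R)$. By Remark \ref{persist}, the strainer constant then stays below $\delta+C\delta^{1/(6n+2)}\leq\delta'$. So the iteration never stops, and $(H_j)$ holds. The theorem is $(H_0)$.
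\end{proof}

\begin{thm}\label{smooth}
Suppose $(M,g)$ is complete, non-compact, non-flat and $\e$-pinched. Then $M$ carries a complete $\frac\e4$-pinched metric with $\Scal>0$ and
\begin{equation}\label{derivs}
|\nabla^l\calr|\leq C_l\,\Scal^{1+l/2}\qquad\text{for all }l\geq0.
\end{equation}
\end{thm}

\begin{proof}
Reduce $\delta$ in Theorem \ref{decay} so that $C\delta\leq1$, and let $\sigma(x)=\sup\{r:\Theta(x,r)\leq\delta\}>0$. This is finite, by Theorem \ref{decay} and because $\Theta(x,1)>0$. Thus $\Theta(x,\sigma(x))=\delta$. Theorem \ref{decay} and doubling also show that $\sigma\geq c\sigma(x)$ on $B(x,c\sigma(x))$. So $\rho(x):=\inf_y(\sigma(y)+d(x,y))$ is $1$-Lipschitz, with $c\sigma\leq\rho\leq\sigma$. Lemma \ref{flow} applies to $\rho$, and Lemma \ref{doubling} gives
\begin{equation}\label{alower}
a\geq c\rho^{-2}(t/\rho^2)^{D/2}.
\end{equation}
In particular $b\leq2a$ when $t/\rho^2$ is small.

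Let $\theta>0$ be small. For $t$ comparable to $\theta^2\rho(x)^2$, the metrics $g(t)$ near $x$ have bounded curvature derivatives on the scale $\sqrt t$, and are comparable to each other in every $C^l$. Mollify $\rho$ on this scale, using their exponential maps and a partition of unity. This gives $\tilde\rho\in[\rho/2,2\rho]$ with $|\nabla^l\tilde\rho|\leq C_l(\theta\rho)^{1-l}$ for $l\geq1$. Then $T:=\theta^2\tilde\rho^2$ satisfies $|\nabla^lT|\leq C_l\theta\,T^{1-l/2}$ for $l\geq1$.

Define $\hat g(x):=g(x,T(x))$. It is complete by Lemma \ref{flow}(b). Fix $x_0$, and put $t_0=T(x_0)$ and $a_0=a(x_0,t_0)$. Since $\hat g-g(t_0)=-2\int_{t_0}^T\Ric\,dt$, Lemma \ref{flow}(a) gives
$$|\nabla^l(\hat g-g(t_0))|_{g(t_0)}\leq C_l\,\theta\,a_0\,t_0^{1-l/2}\quad\text{at }x_0.$$
So the curvature tensors of $\hat g$ and $g(t_0)$ differ at $x_0$ by at most $C\theta a_0$. By Lemma \ref{flow}(c), we can fix $\theta$ so that $\hat g$ is $\frac\e4$-pinched, with $\Scal_{\hat g}(x_0)\geq ca_0$. We also have $|\nabla^l\calr_{\hat g}|\leq C_la_0t_0^{-l/2}$ at $x_0$. By \eqref{alower}, $a_0t_0\geq c(\theta)$, and \eqref{derivs} follows.
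\end{proof}

\section{Limit spaces}\label{limits}

In this section $(M,g)$ is complete, non-compact and $\e$-pinched, has $\Scal>0$, and satisfies \eqref{derivs}. Constants may now depend on $(M,g)$. By \eqref{derivs}, the function $s:=\Scal^{-1/2}$ is Lipschitz.

\begin{lem}\label{hardy}
Suppose $s>0$ is $\Lambda$-Lipschitz on an open interval $I$, and $\int\chi^2s^{-2}\leq\Lambda\int\chi'^2$ for all compactly supported $\chi$. Then $I\neq\R$ and $s(t)\geq c(\Lambda)\dist(t,\partial I)$.
\end{lem}

\begin{proof}
Suppose $s(t)\leq\ell<\dist(t,\partial I)$, and take $\chi=(1-|\cdot-t|/\ell)_+$. The left side is at least $c(\Lambda)/s(t)$, and the right side is $2\Lambda/\ell$.
\end{proof}

Since $\Ric\geq\e s^{-2}$, the lemma applies along each minimising geodesic $\gamma:[0,\ell]\to M$ and gives
\begin{equation}\label{thick}
s(\gamma(t))\geq c\min(t,\ell-t).
\end{equation}
So every ball $B(x,r)$ contains a ball of radius $cr$ on which $\Scal\leq Cr^{-2}$. By doubling, $\Theta(x,r)\leq C$. On the other hand $\Theta(x,s(x))\geq c$. The second inequality of Lemma \ref{doubling} therefore implies
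\begin{equation}\label{cubic}
\VolB(x,s(x))\leq C\big(s(x)/r\big)^3\VolB(x,r)\qquad\text{for }r\geq s(x).
\end{equation}

By a \emph{limit space} we mean a pointed measured Gromov--Hausdorff limit $(X,\nu)$ of rescalings of $(M,g)$, with arbitrary base points and renormalised volumes. The rescaled functions $s$ converge to a Lipschitz function $s$ on $X$. Put $S=\{s=0\}$ and $X_0=X\setminus S$. Inequality \eqref{cubic} passes to $\nu$. Any two points are joined by a minimising geodesic satisfying \eqref{thick}, so $X_0$ is dense and connected.

We recall Fukaya's description of $X_0$ \cite{Fuk87,Fuk88}, which is local and applies because of \eqref{derivs}. Each point has a neighbourhood isometric to the quotient of a smooth Riemannian $n$-ball by a closed local Lie group of isometries, whose Lie algebra $\n$ is nilpotent. We call the ball a \emph{chart}. It is a smooth limit of pull-backs of the rescaled metrics, so it is $\e$-pinched with $\Scal=s^{-2}$. Transition maps between charts are isometries preserving $\n$.

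The principal orbits form an open dense Riemannian manifold in $X_0$, whose dimension we call $k$. On it the limit measure is the quotient of the volume by Haar measure:
$$\nu=w\,\h^k,\qquad w=|\xi_1\wedge\dots\wedge\xi_{n-k}|,$$
for a suitable local basis $\xi_a$ of $\n$. By Kleiner's lemma \cite[Chapter 3]{AB}, a minimising geodesic in $X_0$ between principal points consists of principal points. We may therefore use geodesic polar coordinates about a principal point.

If $\xi\in\n$ vanishes at a point, then $\mathrm{ad}\,\xi$ is both nilpotent and skew-symmetric for an inner product on $\n$. So $\xi$ is central. We write $\ax\subset X_0$ for the image of the zeros of the non-trivial fields in $\n$. The set $X_0\setminus\ax$ is an orbifold containing the principal points, on which $w$ is smooth and positive.

Lifting a minimising geodesic horizontally through charts, \eqref{hess} applies to the lift of $d=d(p,\cdot)$ for $p\in X_0$. As $s$ is Lipschitz, it gives
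\begin{equation}\label{hess2}
\nabla^2d(e_1,e_1)+\nabla^2d(e_2,e_2)\leq\frac2d-c\,\frac{\min(d,s)}{s^2}
\end{equation}
for orthonormal $e_1,e_2\perp\nabla d$. At a principal point, the horizontal part of this Hessian is the Hessian on $X_0$, and its vertical trace is $\langle\nabla\log w,\nabla d\rangle$.

Orbits are locally nilpotent groups with invariant metrics, so their scalar curvature is non-positive. If $v_a$ is an orthonormal vertical frame, O'Neill's formulae \cite[Chapter 9]{Besse} give
\begin{align}
\sum_a\Ric(v_a,v_a)&\leq-w''/w&&\text{if }k=1,\label{on1}\\
\sum_a\Ric(v_a,v_a)&\leq-\Delta w/w+2|A|^2,\qquad K_X=K(e_1,e_2)+3|A|^2&&\text{if }k=2.\label{on2}
\end{align}
In \eqref{on2}, $e_1,e_2$ is a horizontal frame, $A$ is the vertical part of $\frac12[e_1,e_2]$, and $\Delta$ and $K_X$ are the Laplacian and Gauss curvature of $X_0$.

\begin{lem}\label{dimtwo}
Every limit space has $k\geq2$. If $S\neq\emptyset$, then $k=2$.
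\end{lem}

\begin{proof}
If $k=1$, then $X$ is a line or half-line, and $w$ is concave by \eqref{on1}. So $\nu(B(y,r))=O(r^2)$ as $r\to\infty$, contradicting \eqref{cubic}.

Suppose $k\ge3$ and $o\in S$. Let $J(t)$ be the polar density of $\h^k$ about a principal point $y$. For $t\geq s(y)$ we have $s\leq Ct$. Averaging \eqref{hess2} over the $k-1\geq2$ horizontal directions gives $J'/J\leq(k-1)/t$ for all $t$, and $J'/J\leq(k-1-c)/t$ for $t\geq s(y)$. Hence the principal part of $B(y,2)$ has $\h^k$-measure at most $Cs(y)^c$. Letting $y\to o$ gives a contradiction.
\end{proof}

For the rest of this section, $X$ is a limit space with $k=2$.

\begin{lem}\label{wbound}
On $X_0\setminus\ax$ we have $\nabla w\neq0$. On each bounded part of it, $w\leq Cs$, with $C$ depending on that part and on $X$.
\end{lem}

\begin{proof}
By \eqref{hess2}, $\langle\nabla\log w,\nabla d\rangle\leq-c/s$ at principal points with $d\geq Cs$. So $|\nabla\log w|\geq c/s$ on $X_0\setminus\ax$.

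Next, $\h^2(B(z,c_1s(z)))\geq c\,s(z)^2$ for $z\in X_0$ and any small fixed $c_1$. Indeed, these balls have curvature at least $-Cs(z)^{-2}$ in the sense of Alexandrov. If the bound failed, rescaling by $1/s(z)$ would produce a limit space with $k\leq1$ \cite{BGP}, contrary to Lemma \ref{dimtwo}.

Let $y$ be principal, and let $L$ be a large constant. By \eqref{thick} there is $z$ at distance $Ls(y)$ from $y$ with $s(z)\geq cLs(y)$. Join $y$ to the principal points of $B(z,c_1s(z))$ by minimising geodesics. On these we have $s\geq c\,s(y)$ by \eqref{thick}, and so $K_X\geq-Cs(y)^{-2}$. By volume comparison, their initial pieces of length $s(y)$ sweep out area at least $c\,s(y)^2$. On those pieces $w\geq w(y)$, by the first paragraph with $d$ the distance from the far endpoint. Thus $w(y)s(y)^2\leq C\nu(B(y,s(y)))$, and \eqref{cubic} concludes the proof.
\end{proof}

\begin{lem}\label{noaxis}
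Every point of $S$ lies in the closure of $\ax$.
\end{lem}

\begin{proof}
Suppose $o\in S$ and $\overline{B(o,r_0)}\cap\ax=\emptyset$. Let $\phi=\log w$. Multiply the metric of the orbifold $\Omega=X_0\cap B(o,r_0)$ by $w^2$, and let $\tilde K$ be the new curvature. By \eqref{on2},
$$w^2\tilde K-|\nabla\phi|^2=K_X-\frac{\Delta w}w\geq K(e_1,e_2)+\sum_a\Ric(v_a,v_a)=\tfrac12\Scal+\sum_{a<b}K(v_a,v_b).$$
The last sum is non-negative because $n-2\geq3$. So $w^2\tilde K\geq|\nabla\phi|^2+\frac12s^{-2}$.

Take a principal point $y$ near $o$. Among curves from $y$ that leave every compact subset of $\Omega$, choose one of least length in the new metric. This length is at most $Cd(o,y)^2$, by Lemma \ref{wbound}. Parametrise the minimiser by the original arclength $t\in(0,\ell)$. Its second variation along the normal field of length $\sqrt w\,\chi$ gives
\begin{equation}\label{stab}
\int\Big(\chi'^2+\phi'\chi\chi'-\tfrac34\phi'^2\chi^2\Big)dt\geq\tfrac12\int\chi^2s^{-2}dt.
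\end{equation}
The left side is at most $\frac43\int\chi'^2$, so $s\geq c\min(t,\ell-t)$ by Lemma \ref{hardy}. In particular $\ell<\infty$.

If $\ell\geq r_0/2$, the middle half of the curve lies in a fixed compact set on which $w\geq c$. This is impossible for $y$ close to $o$. So the curve ends in $S$. Reverse it, so that this end is $t=0$. Then $s\leq Ct$, and $q:=\log(w/t)\leq C$ by Lemma \ref{wbound}.

Put $u=\log t$ and $\chi=\sqrt t\,\zeta(u)$. Writing dots for $u$-derivatives, \eqref{stab} gives
$$\int\Big(\dot\zeta^2+2\zeta\dot\zeta+\dot q\,\zeta(\dot\zeta-\zeta)-\tfrac34\dot q^2\zeta^2\Big)du\geq c\int\zeta^2du.$$
Let $\zeta=1$ on $[u_1,u_2]$, cut off linearly over unit intervals. On those two intervals the left integrand is bounded above, and on $[u_1,u_2]$ it is at most $-\dot q$. Hence
$$c(u_2-u_1)\leq C+q(u_1)-q(u_2).$$
Letting $u_1\to-\infty$ gives a contradiction.
\end{proof}

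We now describe $\ax$. An isotropy algebra of dimension $l\geq1$ is central, and acts faithfully on the normal space to the orbit, which has dimension $2+l$. So $l\leq2$. If $l=2$, the slice is $\R^4$ with the standard torus action. We call its image a \emph{corner}; corners are isolated in $X_0$.

If $l=1$, the slice is $\R^3$ with rotation about a line. The zero set $Z$ of the rotation field $\xi$ is totally geodesic of dimension $n-2$. The algebra $\n/\R\xi$ acts on $Z$ locally freely, with hypersurface orbits. A unit speed geodesic in $Z$ normal to these orbits projects to a curve in $\ax$. Extended maximally through points with $l=1$, such a curve $\sigma:I\to X_0$ is called an \emph{axis}. Every point of $X_0$ has a neighbourhood meeting at most two axes.

\begin{lem}\label{axes}
Each axis can be parametrised on $(0,\infty)$. Then $s(\sigma(t))\geq ct$, and the normal derivative $v(t)$ of $w$ along $\sigma$ satisfies $v>0$ and $v'>0$. Only finitely many axes meet any bounded set.
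\end{lem}

\begin{proof}
Since $|\nabla\xi|$ is constant along $Z$, the function $v$ is locally a positive multiple of the orbit density in $Z$. As $\dim Z\geq3$, we have $\Ric_Z\geq\e s^{-2}$. So \eqref{on1}, applied to $Z$, gives
\begin{equation}\label{vode}
v''\leq-\e s^{-2}v.
\end{equation}
A positive solution of \eqref{vode} implies $\e\int\chi^2s^{-2}\leq\int\chi'^2$. By Lemma \ref{hardy}, $I\neq\R$ and $s\geq c\dist(t,\partial I)$.

At a finite end of $I$, say $t=0$, we claim that $v\to0$. The axis converges either to a corner, where this is clear, or to a point of $S$. In the second case $s\leq Ct$. If the concave function $v$ had a positive limit, \eqref{vode} would give $v'\geq c/t$ near $0$, which is absurd.

Suppose $I$ is bounded, and take $p\in X_0$ very far from $\sigma$. By \eqref{hess2}, any two eigenvalues of $-\nabla^2d$ on $\nabla d^\perp$ have sum at least $c>0$ along $\sigma$. The orthogonal projection onto $TZ$, viewed as a form $T$ on $\nabla d^\perp$, satisfies $0\leq T\leq1$ and $\tr T\geq n-3\geq2$. Remark \ref{algebra} gives $(vd')'/v=\Delta_Zd\leq-c$ in the barrier sense. So $vd'$ is strictly decreasing. But $|d'|\leq1$, and $v$ vanishes at both ends. This is a contradiction.

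Hence we may take $I=(0,\infty)$. Then $v'>0$, since $v$ is positive and strictly concave. If $\sigma(t)$ lies in a given bounded set, then $t\leq Cs(\sigma(t))\leq C$. So $\sigma(1)$ lies in a fixed compact subset of $X_0$, and this set meets only finitely many axes.
\end{proof}

\section{Proof of the main theorem \ref{main}}\label{final}

\begin{proof}
Suppose $(M,g)$ is neither flat nor compact. By Theorem \ref{smooth}, after changing $g$ and $\e$ we are in the setting of Section \ref{limits}. Let $(X,o)$ be a blow-down of $(M,g)$ at a fixed point. Then $o\in S$, so $k=2$ by Lemma \ref{dimtwo}.

By Lemmas \ref{noaxis} and \ref{axes}, every point of $S$ is the initial point of an axis, and $S$ is discrete. Let $\sigma$ be an axis starting at $o$. Choose $r_0>0$ so that $\overline{B(o,r_0)}$ contains no corner and no other point of $S$, and meets only axes starting at $o$.

\textbf{Step 1: the rotation field of $\sigma$ extends to a sector.} Near an axis use Fermi coordinates $(t,\varrho)$, where $\varrho$ is the distance to the axis. Then $w=\varrho\,(v(t)+O(\varrho^2))$. Since $v'>0$, we have $\partial_tw>0$ on a thin region $\{0<\varrho\leq\varrho_0(t)\}$. Only a bounded range of $t$ is relevant, so we may take $\varrho_0$ smooth, positive and increasing, with $\varrho_0(0+)=0$.

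Let $\psi\geq0$ be smooth and decreasing, equal to $1$ near $0$ and supported in $[0,1)$. Define
$$f:=w^2+t\,\psi(\varrho/\varrho_0(t)),$$
with one such extra term for each axis, the regions being disjoint. On $\overline{B(o,r_0)}\setminus\{o\}$, the function $f$ is positive and lifts to a smooth function in charts. It has no critical points: $\partial_tf>0$ on the thin regions, and Lemma \ref{wbound} applies elsewhere. The same lemma shows that $f\to0$ at $o$.

For small $\eta$, the map $f:\{0<f<\eta\}\to(0,\eta)$ is therefore proper. Its normalised gradient flow is equivariant in charts. It identifies $\{0<f<\eta\}$ with the product of $(0,\eta)$ and a compact one-manifold, whose boundary consists of the non-principal points. So the component $Q$ containing the initial part of $\sigma$ is a sector, whose principal part is simply connected.

The rotation field $\xi$ of $\sigma$ is central, so it is fixed by the identity component of each local group. A principal isotropy group acts trivially on its slice, so it preserves the function $|\xi|$ there. Continuing $\xi$ through charts thus gives a well-defined positive function $|\xi|$ on the principal part of $Q$.

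\textbf{Step 2: weighted volume comparison.} Fix $r_1>0$ with $B(o,3r_1)\subset\{f<\eta\}\cup\{o\}$. For small $\tau$ we have $c\tau\leq s(\sigma(\tau))\leq C\tau$, by Lemma \ref{axes}. Since $|\nabla\xi|$ is constant along $Z$, the Killing equation gives $|\xi|\leq C\tau$ on $B(\sigma(\tau),2c_1\tau)$, for some fixed $c_1>0$. On this ball we also have $K_X\geq-C\tau^{-2}$.

Let $y$ be a principal point within $c_1\tau$ of $\sigma(\tau)$, and let $J(t)$ be the polar density of $\h^2$ about $y$. Minimising geodesics of length at most $r_1$ from $y$ to principal points, chosen to satisfy \eqref{thick}, stay in the principal part of $Q$. Along them $J|\xi|\leq C\tau^2$ for $t\leq c_1\tau$.

For $t\geq c_1\tau$ we have $s\leq Ct$. Apply \eqref{hess2} with $e_1$ the horizontal unit normal to the geodesic and $e_2=\xi/|\xi|$. This gives
$$\frac d{dt}\log\big(J|\xi|\big)\leq\frac{2-c}t,$$
where we may assume $c<1$. Integrating,
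$$\int_{B(y,r_1)\cap Q}|\xi|\,d\h^2\leq C\tau^3+C\tau^2\int_{c_1\tau}^{r_1}(t/\tau)^{2-c}dt\leq C\tau^c.$$
Letting $\tau\downarrow0$, we find that $|\xi|$ vanishes almost everywhere on $B(o,r_1/2)\cap Q$. This contradicts Step 1.
\end{proof}

\end{document}
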